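# The rotation set of a smooth torus diffeomorphism can have uncountably many extreme points

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymptotic velocities of the orbits of a torus diffeomorphism isotopic to the identity form a compact convex set, called the *rotation set*. The known non-polygonal examples have regularity at most $C^1$. We construct $C^\infty$ diffeomorphisms, arbitrarily close to the identity, whose rotation sets have a Cantor set of extreme points. The proof rests on a local configuration, called a *lock*, that produces a corner of the rotation set. Encoding orbits by walks in a finite graph, we show that an arbitrarily small perturbation replaces one lock with two.

**Keywords:** rotation sets, torus diffeomorphisms, cycle polytopes, renormalization.

## 1 Introduction

### 1.1 Motivations

Let $\mathcal F$ be the space of $C^\infty$ diffeomorphisms $F$ of $\mathbb R^2$ that commute with integer translations, with the $C^\infty$ topology. These are the lifts of the diffeomorphisms $f$ of $\mathbb T^2$ isotopic to the identity. The *rotation set* of $F$ is

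$$\rho(F):=\Big\{r\in\mathbb R^2 \;\Big|\; \exists\, z_m\in\mathbb R^2,\ n_m\to\infty \text{ such that } \tfrac{F^{n_m}(z_m)-z_m}{n_m}\to r\Big\}.$$

Two classical theorems frame the study of its shape.

**Theorem 1.1** ([7]). *The set $\rho(F)$ is compact and convex. It is upper semicontinuous: every neighborhood of $\rho(F)$ contains $\rho(F')$ for all $F'$ uniformly close enough to $F$.*

**Theorem 1.2** ([5]). *Every convex polygon with rational vertices equals $\rho(F)$ for some $F\in\mathcal F$.*

Other shapes are known to occur in low regularity (see Section 1.3.1). This leaves the question of what smoothness allows. Is the rotation set of a $C^\infty$ diffeomorphism always a polygon? If not, does it at least have only countably many extreme points? We answer both questions in the negative.

### 1.2 Definitions and informal statement of the main results

The *class* of an orbit segment $z,\dots,F^n(z)$ is $(F^n(z)-z,\,n)\in\mathbb R^3$. Its last coordinate is its *time*. A linear form $\lambda$ on $\mathbb R^3$ is a *barrier* if it is bounded above on the classes of all orbit segments. In that case $\lambda(r,1)\le0$ for all $r\in\rho(F)$.

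For $c=(p,q)\in\mathbb Z^2\times\mathbb Z$ we set $F_c:=F^q-p$, which defines an action of $\mathbb Z^3$. If $q>0$ we write $[c]:=p/q$.

**Definition 1.3.** Let $u=(p,q)$ with $q>0$. A *channel* of class $u$ is a smoothly embedded rectangle $R\cong[-2,2]\times[-1,1]$, with coordinates $(x,y)$, such that:

1. $R$ projects injectively to $\mathbb T^2$, and its projection is disjoint from its images under $f,\dots,f^{q-1}$;
2. $F_u$ agrees with the time-one map of a smooth field $g(x)\partial_x$ wherever the latter is defined in $R$, where $g\ge0$ vanishes exactly on $[-1,1]$.

We call $y$ the *height*. The square $[-1,1]^2$ is the *wall*. It consists of fixed points of $F_u$, so $[u]\in\rho(F)$.

The *entrance* and the *exit* are the parts of $R$ where $|y|<1$ and $x<-1$, respectively $x>1$. On each of them we replace $x$ by a primitive $t$ of $1/g$, so that $F_u$ becomes $(t,y)\mapsto(t+1,y)$. By equivariance, these coordinates extend to injective immersions

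$$\mathrm{en},\ \mathrm{ex}:\ \mathbb R\times(-1,1)\to\mathbb R^2 .$$

There is a *route of class $c\in\mathbb Z^3$* from $\xi=(t,y)$ to $\xi'=(t',y')$ if $F_c(\mathrm{ex}\,\xi)=\mathrm{en}\,\xi'$.

Given a basis $(u,v,w)$ of $\mathbb Z^3$, write $c=j(c)u+k(c)v+\ell(c)w$. We call $\ell(c)$ the *level* and $k(c)$ the *row* of $c$.

**Definition 1.4.** A *lock* is a channel of class $u$, together with a basis $(u,v,w)$ of $\mathbb Z^3$ and a height $y_*$, such that:

* **(L1)** $\ell$ and $-k$ are barriers.
* **(L2)** Every route has level at most $1$, and every route of level $1$ has non-negative row.
* **(L3)** Among the routes of class $w$ starting at height $y_*$, the final height attains its maximum at a route where $\partial y'/\partial y>0$. Some route of class $w+v$ starting at height $y_*$ ends strictly above this maximum.

Two locks are *independent* if the barriers $\ell$ and $-k$ of each are negative on the class $u$ of the other. In particular, their rotation vectors $[u]$ are distinct.

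The following facts about routes are used throughout.

**Observation 1.5.**

1. A route of class $c$ from $\xi$ to $\xi'$ gives one of class $c$ from $\xi+(1,0)$ to $\xi'+(1,0)$, and one of class $c+u$ from $\xi$ to $\xi'+(1,0)$. Up to the latter ambiguity, each point starts at most one route.
2. The routes of a fixed class form a closed subset of $(\mathbb R\times(-1,1))^2$. This subset is the graph of an orientation-preserving diffeomorphism between open sets.
3. There is a constant $C$ such that routes of class $iw+kv$ satisfy $t'-t\le C(1+|i|+|k|)$.

The first two items follow from Definition 1.3. For the third, use the first to move both ends into fixed fundamental domains inside $R$. The class becomes $iw+kv+(t-t'+O(1))u$. Its time is non-negative, because an orbit that starts in the entrance never reaches the exit.

Our first result is the existence of a smooth rotation set with a Cantor set of extreme points (Theorem 2.1). The second puts the routes of classes $w$ and $w+v$ of any lock in a normal form (Theorem 3.1). The third uses this form to split a lock into two independent locks (Theorem 4.1). The first result follows by iterating the third.

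### 1.3 State-of-the-art and a conjecture

#### 1.3.1 Shapes of rotation sets

Passeggi [8] showed that rational polygons are typical among homeomorphisms. The first non-polygonal rotation set is due to Kwapisz [6]. It comes from a $C^1$ diffeomorphism built from Denjoy circle maps, and its extreme points have two accumulation points. Boyland, de Carvalho and Hall [3] described a family of homeomorphisms whose non-polygonal rotation sets have one or two such accumulation points. See also [9].

All these sets have countably many extreme points, and the existence of an example with uncountably many is recorded as open in [4]. Our concern is the smooth category. We know of no earlier diffeomorphism of class $C^2$ whose rotation set is not a (possibly degenerate) polygon.

The construction below uses dissipation, but we expect that this can be avoided.

**Conjecture 1.6.** Some area-preserving $F\in\mathcal F$ has a rotation set with uncountably many extreme points.

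#### 1.3.2 Feasible regions and cycle polytopes

Our choice of problem was prompted by the work of Borga and Penaguiao [2] on consecutive patterns of permutations. They encode a long permutation by a walk in a finite graph and cut the walk into simple cycles and a short remainder. The region of limiting statistics is then a cycle polytope, whose faces correspond to subgraphs. Ziemian [10] obtained a similar description for rotation sets of subshifts of finite type.

A single finite graph yields only a polytope, whereas our construction has infinitely many scales. Each new lock can be associated with a face of a cycle polytope, and its basis $(u,v,w)$ can be read from the simple cycles and the remainder (Section 4.4). As with the inflation used in [2], each scale is inserted without disturbing the coarser ones. Bounding orbits by monotone circle maps is in the spirit of [3, 6].

#### 1.3.3 Renormalization near the identity

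Berger, Gourmelon and Helfter [1] realized arbitrary diffeomorphisms isotopic to the identity as return maps of maps close to the identity. Proposition 4.2 is a version of their theorem for channels. We prove the form that we need, and the method of that proof is theirs.

## 2 First main result: A Cantor set of extreme points

**Theorem 2.1.** *Every neighborhood of the identity in $\mathcal F$ contains a map $F$ such that the set of extreme points of $\rho(F)$ contains a Cantor set.*

We first produce one lock.

**Proposition 2.2.** *Every neighborhood of the identity in $\mathcal F$ contains a map with a lock.*

*Proof.* Let $g\ge0$ be a small smooth $1$-periodic function that vanishes exactly on one closed arc of the circle. Let $\varphi$ be the time-one map of $g\partial_x$. Let $R$ be the product of a slightly larger arc with $[-\varepsilon,1-2\varepsilon]$.

Choose a small smooth periodic function $\psi$ with range $[-3\varepsilon,0]$. We take it supported in a short arc that is disjoint from the arc defining $R$ and from its own images under $\varphi$. Set

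$$F(x,y)=(\varphi(x),\,y+\psi(x)),\qquad u=(0,0,1),\quad v=(0,-1,0),\quad w=(1,0,0).$$

Then $R$ is a channel. Each orbit meets the support of $\psi$ at most once and has bounded displacement, which gives (L1).

Every route has level $1$. A route of row $k$ takes the height $y$ to $y+\psi(x)+k$ for some $x$, which forces $k\ge0$. This gives (L2).

From height $0$, the routes of class $w$ have maximal final height $0$, with $\partial y'/\partial y=1$. A route of class $w+v$ ends at height $1-3\varepsilon$. This gives (L3). $\square$

*Proof of Theorem 2.1.* Start with a map $F_0$ from Proposition 2.2. We construct maps $F_n$ with $2^n$ pairwise independent locks. We also choose disjoint closed discs of radius at most $2^{-n}$ centered at their rotation vectors.

Consider a lock of $F_n$ and its disc $D$. By (L1), the affine function $r\mapsto(\ell-k)(r,1)$ has $[u]$ as its unique maximizer on $\rho(F_n)$. By compactness there is $\eta_n>0$ with the following property:

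> If a compact convex set lies in the $\eta_n$-neighborhood of $\rho(F_n)$ and contains a point within $\eta_n$ of $[u]$, then it has an extreme point in $D$.

Indeed, for small $\eta_n$ all maximizers of the affine function on such a set lie in $D$, and one of them is extreme. Take $\eta_n$ valid for all $2^n$ locks and smaller than all the radii.

Apply Theorem 4.1 to each of these locks in turn to obtain $F_{n+1}$. We can require that the two vectors replacing $[u]$, together with their discs, lie within $\eta_n$ of $[u]$. We take the perturbations so small that $F_n$ converges to some $F\in\mathcal F$ in the prescribed neighborhood of the identity. By Theorem 1.1, we can also arrange that $\rho(F)$ lies in the $\eta_n$-neighborhood of $\rho(F_n)$ for every $n$.

The nested discs define a Cantor set $K$. Each point of $K$ is a limit of points of $\rho(F_n)$, so $K\subseteq\rho(F)$ by upper semicontinuity at $F$. Therefore every disc contains an extreme point of $\rho(F)$. The extreme points of a planar compact convex set form a closed set, so every point of $K$ is extreme. $\square$

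**Observation 2.3.** A line contains at most two extreme points. Hence, for all but countably many $(r_1,r_2)\in K$, the numbers $1,r_1,r_2$ are rationally independent.

## 3 Second main result: A normal form for routes

Let $\mathcal D$ be the group of diffeomorphisms of $\mathbb R\times(-1,1)$ obtained by integrating smooth time-dependent vector fields that are $1$-periodic in $t$ and vanish outside a compact set of heights. It contains every orientation-preserving diffeomorphism that commutes with $t\mapsto t+1$, is the identity outside a compact set of heights, and preserves one of the two coordinates.

Fix a lock. We reparametrize heights increasingly so that they range over $\mathbb R$ and $y_*=0$. A *frame* is a pair of coordinate changes in $\mathcal D$, one for the exit and one for the entrance, followed by the rescaling $s=20t$. Its *size* is the largest displacement of $t$ under these two changes. We put

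$$J=[-1,1],\qquad S_a=[-35,-5],\qquad S_b=[5,35],\qquad \iota(s,y)=(s+10,-y).$$

**Theorem 3.1.** *There is a constant $C$ such that, for every $\Delta>0$, some frame of size at most $C$ has the following properties. They concern routes $(s,y)\mapsto(s',y')$ with $y\in J$.*

* **(N1)** *Each $(s,y)\in[-4,4]\times J$ starts a route of class $w$, which ends at $(s,\,y-4s-20)$.*
* **(N2)** *Any other route of class $w$ with $s\le14$ and $y'\in S_a$ has $s'<-4$.*
* **(N3)** *After conjugation by $\iota$, the routes of class $w+v$ satisfy (N1) and (N2).*
* **(N4)** *A route of class $w$ with $y'\in S_b$ has $s'-s\le-\Delta$.*

*Proof.* We choose one route of each class, determine their orientations, and magnify.

**Step 1: the first route.** Let $Y$ be the maximum in (L3), attained from $(t_0,0)$. At this route $\partial y'/\partial t=0$ and $\partial y'/\partial y>0$, so $\partial t'/\partial t>0$.

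Raise the line $y=0$ by a small periodic bump supported in a short interval around $t_0$. The routes of class $w$ from the new line that end above $Y$ then exist, and they start only in translates of this interval. Along this interval $t'$ is increasing and varies by less than $1$.

Also tilt the line slightly near the start of the route of class $w+v$ in (L3), so that $\partial y'/\partial t\ne0$ there. That route still ends above all routes of class $w$ from the line. After a change of exit coordinates, the new line is again $y=0$.

By Sard's theorem we can choose heights $Y<z_a<z_b$ with the following properties, for routes starting on the line:

* $z_a$ is an attained regular value of the final height in class $w$;
* $z_b$ is an attained regular value of the final height in class $w+v$, and it is not attained in class $w$.

Let $X_a$ be the set of pairs $(t,t')$ for which there is a route of class $w$ from $(t,0)$ to $(t',z_a)$. Define $X_b$ in the same way from $w+v$ and $z_b$. By Observation 1.5, both sets are closed, discrete and invariant under translation by $(1,1)$, and $t'-t$ is bounded above on them.

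Let $(t_-,t_-')$ and $(t_a,t_a')$ be the first and last elements of $X_a$ in the short interval around $t_0$. We have $\partial y'/\partial t>0$ at the first and $\partial y'/\partial t<0$ at the last.

**Step 2: the second route.** Every point of $[t_-,t_a]\times\{0\}$ starts a route of class $w$. Hence every element of $X_b$ has a translate with $t\in(t_a,t_-+1)$. Among these translates, let $(t_b,t_b')$ be the one with largest $t'$. By construction,

$$\begin{aligned}
&(t,t')\in X_a,\ t\le t_b,\ t'\ge t_a' &&\Longrightarrow\quad (t,t')=(t_a,t_a'),\\
&(t,t')\in X_b,\ t\le t_a+1,\ t'\ge t_b' &&\Longrightarrow\quad (t,t')=(t_b,t_b').
\end{aligned}\tag{1}$$

We claim that $\partial y'/\partial t>0$ at $(t_b,t_b')$. Consider the injective curves

$$\gamma(t)=\mathrm{ex}(t,0),\qquad E_a(t)=F_w^{-1}\mathrm{en}(t,z_a),\qquad E_b(t)=F_{w+v}^{-1}\mathrm{en}(t,z_b).$$

The map $F_u$ shifts each parameter by $1$. The curves $E_a$ and $E_b$ are disjoint, and they cross $\gamma$ transversally at the points given by $X_a$ and $X_b$. Orient the plane so that height increases to the left of each curve.

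The arcs $\gamma([t_a,t_-+1])$ and $E_a([t_a',t_-'+1])$ form a Jordan curve $\Gamma$. Let $\Omega$ be the component of its complement on the left of the first arc. That arc leaves $E_a$ to the right and comes back from the right, further along $E_a$. So both continuations of $E_a$ start outside $\overline\Omega$. They never meet $\Gamma$ again, so they stay outside.

The curves $F_u^{\pm1}(\Gamma)$ are disjoint from $\Gamma$ and meet these continuations, so they also lie outside $\overline\Omega$. It follows that $F_u(\Omega)\cap\Omega=\emptyset$. Thus $F_u$ has no fixed point in $\overline\Omega$.

As $t\to+\infty$, the point $E_b(t)$ converges to a fixed point of $F_u$. The last crossing of $E_b$ with $\Gamma$ therefore leaves $\Omega$. This crossing is $(t_b,t_b')$, and there $E_b$ passes from the left of $\gamma$ to its right. Equivalently, $\gamma$ passes from the right of $E_b$ to its left, which proves the claim.

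**Step 3: linearization.** We change coordinates so that, near the two chosen routes, the route maps are

$$(t_a+\tau,y)\mapsto(t_a'+\tau,\ z_a+y-\tau),\qquad (t_b+\tau,y)\mapsto(t_b'+\tau,\ z_b+y+\tau).\tag{2}$$

On the exit side, define $\tau$ by the required formula for the final height. By the signs found above, $\tau$ is increasing in $t$. On the entrance side, use the same $\tau$ as first coordinate. It is increasing in $t'$ because route maps preserve orientation. These germs extend to height-preserving elements of $\mathcal D$ with arbitrarily small supports, and (1) is unaffected.

**Step 4: magnification.** For small $\theta>0$, choose exit coordinates that are a product map on $|y|\le\theta$ and satisfy

$$(t_a+4\theta s,\theta y)\mapsto(s,y),\qquad(t_b+4\theta s,\theta y)\mapsto(10+s,y)\qquad(|s|\le4,\ |y|\le1).$$

Choose entrance coordinates that are a product map on each of the two strips $|y'-z_a|\le15\theta$ and $|y'-z_b|\le15\theta$, and satisfy

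$$(t_a'+4\theta s,z_a+\theta z)\mapsto(s,z-20),\qquad(t_b'+4\theta s,z_b+\theta z)\mapsto(10+s,z+20)$$

for $|s|\le4$ and $|z|\le15$. The horizontal factors are lifts of circle diffeomorphisms with one prescribed value. The size of the frame is therefore bounded independently of $\theta$. Property (N1) follows from (2).

Now consider routes of class $w$ with $s\le14$, $y\in J$, $y'\in S_a$ and $s'\ge-4$. In the coordinates of Step 3 they stay in a compact set, by Observation 1.5(3). As $\theta\to0$, they can accumulate only at the route $(t_a,t_a')$, by (1). For small $\theta$ they are thus all given by (2). Then $|\tau|\le16\theta$, that is, $|s|\le4$. This proves (N2), and the same argument proves (N3).

Finally, suppose that (N4) fails for arbitrarily small $\theta$. The same compactness argument gives a route of class $w$ from height $0$ to height $z_b$, contrary to the choice of $z_b$. $\square$

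## 4 Third main result: One lock splits into two

**Theorem 4.1.** *Let $L,L_1,\dots,L_m$ be pairwise independent locks of $F\in\mathcal F$. Arbitrarily close to $F$ there is $F'\in\mathcal F$ with pairwise independent locks $L_a,L_b,L_1,\dots,L_m$. The rotation vectors of $L_a$ and $L_b$ can be taken arbitrarily close to that of $L$.*

Throughout this section, $R$ and $(u,v,w)$ belong to $L$. We fix a rectangle $R_0=[-1-\varepsilon,1+\varepsilon]\times[-1,1]$ with $\varepsilon$ small. The perturbation will be $F'=\Psi\circ F$, where $\Psi$ is supported in the integer translates of $R_0$.

### 4.1 Opening the channel

We first show that orbits can be sent through the wall with any prescribed effect. In this subsection heights range over $(-1,1)$.

**Proposition 4.2** (after [1]). *Let $\Theta\in\mathcal D$ be the identity outside a compact set $K$ of heights, and let $\mathcal N$ be a neighborhood of the identity. For every large integer $N$ there are $\Psi\in\mathcal N$, supported in $R_0$, and a function $T:(-1,1)\to[N,\infty]$, equal to $N$ on $K$, with the following property.*

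*An $F'_u$-orbit that approaches $R_0$ with entrance coordinates $(t,y)$ leaves $R_0$ if and only if $T(y)<\infty$. On leaving, $n$ iterations later, it has exit coordinates*

$$\Theta(t,y)+(n-T(y),\,0).$$

*Proof.* Fix an open interval $I\supset K$ whose closure lies in $(-1,1)$. Call a coordinate $r:I\to\mathbb R$ *admissible* if the fields $\partial_r$ and $r\partial_r$ extend smoothly by zero outside $I$. For example, take $r=\pm\exp\exp(1/d)$ near the endpoints, where $d$ is the distance to the endpoint. An *elementary map* is one of

$$(t,y)\mapsto(t+\phi(y),y),\qquad(t,r)\mapsto(t,r+\psi(t)),$$

where $\phi$ is supported in $I$, $\psi$ is periodic and $r$ is admissible.

**Approximation.** We show that $\Theta$ lies in the $C^\infty$ closure $\mathcal G$ of the group generated by elementary maps. By Trotter's product formula, the fields whose flows lie in $\mathcal G$ form a closed vector space.

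If $\zeta$ has compact support in $I$ and $C$ is large, then $C\partial_r+\zeta(y)\partial_y$ is the coordinate field of another admissible coordinate. So the space contains all fields $\psi(t)\zeta(y)\partial_y$, and hence all periodic vertical fields supported in $I$. Conjugating by a shear with $\phi(y)=y$ on the support gives all such multiples of $\partial_t+\partial_y$. The space thus contains all periodic fields supported in $I$. Enlarging $I$ to contain the support of an isotopy to $\Theta$, we obtain $\Theta\in\mathcal G$.

We may therefore write $\Theta=\Theta_n\circ\dots\circ\Theta_1\circ\Theta_0$, where $\Theta_1,\dots,\Theta_n$ are elementary and $\Theta_0$ is as close to the identity as we wish.

**A slow flow.** Replace the field of the channel by

$$\big(g(x)+\chi(y)(\delta_0g_0(x)+\delta g_1(x))\big)\partial_x .$$

Here $0\le\chi\le1$ is compactly supported and equals $1$ near $\overline I$. The functions $g_0,g_1\ge0$ are supported close to $[-1,1]$ and have positive sum on $[-1,1]$. We take $(g_0,g_1)=(1,0)$ on $[-1,-\frac12]$ and $(g_0,g_1)=(0,1)$ on $[0,1]$.

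For small $\delta_0$ and $\delta$, the time-one map is a small perturbation of $F_u$. It has the stated property with $\Theta$ replaced by the identity. The function $T$ is constant and minimal where $\chi=1$. This minimal value is continuous in $\delta$ and tends to infinity as $\delta\to0$, so it takes every large integer value.

**Insertion.** Where $\chi=1$, extend $t$ as the time coordinate of the new flow, so that the map is $G(t,y)=(t+1,y)$. Suppose that a diffeomorphism $U$ of a vertical strip is the identity near the left end and equals $\Theta_i$ near the right end. Replacing $G$ by $UGU^{-1}$ changes nothing near the ends and composes the transit with $\Theta_i$. It remains to make each such replacement small.

Fix $\delta_0$ first. On $[-1,-\frac12]$, take $U=\mathrm{id}+\omega\cdot(\Theta_0-\mathrm{id})$, where $\omega$ is a smooth step from $0$ to $1$. This is small if $\Theta_0$ is close enough to the identity. We now fix such a factorization of $\Theta$ and divide $[0,1]$ into $n$ intervals, one for each elementary map.

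For a map of the first kind, take $U(x,y)=(x+\delta\omega(x)\phi(y),y)$. It tends to the identity as $\delta\to0$.

For a map of the second kind, take three steps $\omega_1,\omega_2,\omega_3$ that rise on successive disjoint intervals. Put $\kappa=\delta^{-1/2}$ and let $U$ act by

$$r\mapsto e^{\kappa\omega_3(x)}\big(e^{-\kappa\omega_1(x)}r+e^{-\kappa}\omega_2(x)\psi(t)\big).$$

On the first and third intervals, $UGU^{-1}$ moves heights along $r\partial_r$ for a time $\mp\kappa(\omega_i(x+\delta)-\omega_i(x))$. On the second, it moves them along $\partial_r$ for a time $e^{-\kappa}(\omega_2(x+\delta)-\omega_2(x))\psi(t)$, where $t=x/\delta+\text{const}$. The $C^j$ norms of these times are $O(\delta^{1/2})$ and $O(e^{-\kappa}\delta^{-j})$ respectively. Both tend to zero with $\delta$, which completes the proof. $\square$

A *return* of class $c$ is a route of class $c$, from $\xi$ to $\xi'$, followed by the transit. It goes from the exit point $\xi$ to the exit point $\Theta(\xi')-(T,0)$. As with routes, adding $u$ to the class adds one period to the endpoint.

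Every $F'$-orbit segment alternates between $F$-orbit segments and *stays* in $R_0$. The class of a stay is a non-negative multiple of $u$, up to a bounded error. So an $F'$-orbit segment is a sequence of returns, apart from a bounded number of pieces at its two ends.

### 4.2 The perturbation

We use large integers $\sigma$, $\Delta$, $M$, $N$, chosen in this order. We work in the frame that Theorem 3.1 gives for $\Delta$, where the period is $20$.

Fix a diffeomorphism $h$ of $\mathbb R$ with $h(s+20)=h(s)+20$ and the following values.

| $s$ | $-3$ | $-2$ | $1$ | $3/2$ | $2$ | $3$ | $17$ |
|---|---|---|---|---|---|---|---|
| $h(s)$ | $-8$ | $-1/2$ | $2$ | $8$ | $9$ | $23/2$ | $12$ |

Near $[-\frac18,\frac18]$, we require $h$ to be the time-one map of a smooth non-negative field that vanishes exactly on this interval. On the rest of $[-2,3]$ we require $h(s)>s$.

Put $\bar y=-\frac12$ and $J_a=[-\frac34,-\frac14]$. For $y\in J$ define

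$$\eta(s,y)=\bar y+(1-\mu(s))\,\frac{y-\bar y}{100}+\mu(s)\,e(y-\bar y).$$

Here $\mu$ is a periodic bump with values in $[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ on $[1,19]$. The function $e$ has positive derivative, is the identity on $[-\frac1{10},\frac1{10}]$, and satisfies $|e(z)|\le\min(|z|,\frac18)$. Thus $\eta(s,y)$ is increasing in $y$, lies between $\bar y$ and $y$, and is within $\frac18$ of $\bar y$.

Let $\hat s$ be a smooth periodic function of $s$ with $|\hat s|<\frac72$, with $\hat s=s$ on $[-3,3]$, and with $\hat s\le s$ on $[3,4]$. Choose $V\in\mathcal D$ that preserves $s$, commutes with $\iota$, maps $\mathbb R\times S_a$ onto $\mathbb R\times J_a$, and satisfies

$$V(s,\ y-4\hat s-20)=(s,\ \eta(s,y))\qquad(y\in J).$$

Next let $H(s,y)=(h_y(s)+20\,d(y),\ y)$. We take $h_y=h$ for $y\in J_a$, $h_y(s)=h(s-10)+10$ for $y\in-J_a$, and $h_y=\mathrm{id}$ for $|y|\ge1$, with convex interpolation in between. The function $d$ is

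$$d(y)=M\,\zeta(y)+(M+\sigma)\,\zeta(-y),$$

where $0\le\zeta\le1$ is supported in $J_a$ and equals $1$ within $\frac18$ of $\bar y$.

Let $\Theta$ be the element of $\mathcal D$ that reads $H\circ V$ in the frame. Define $F'$ by Proposition 4.2, with $K$ large enough to cover both strips $S_a$ and $S_b$. Put

$$A=w+(N-M)u,\qquad B=w+v+(N-M-\sigma)u .$$

Then $(A,B,u)$ is a basis of $\mathbb Z^3$.

A return starting in $\mathbb R\times J$ is an *$a$-step* if its route has class $w$ and ends in $\mathbb R\times S_a$. It is a *$b$-step* if its route has class $w+v$ and ends in $\mathbb R\times S_b$. We always represent these steps with classes $A$ and $B$. All other returns are *irregular*.

Steps end in $\mathbb R\times J$. By (N1) and (N2), $a$-steps $(s,y)\mapsto(s',y')$ obey the following rules and their translates by periods.

* **(S1)** Each $(s,y)\in[-3,3]\times J$ starts an $a$-step, which ends at $(h(s),\eta(s,y))$.
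* **(S2)** If $s\le14$, then either $s'<-8$, or $s\in[-4,4]$ and $s'\le h(s)$.
* **(S3)** If $s\in[0,4]$, then $y'\le\eta(s,y)$.

By (N3), the rules for $b$-steps are the conjugates of these by $\iota$.

### 4.3 New barriers

For $\alpha,\beta\in[0,1]$, let $\lambda_{\alpha,\beta}$ be the linear form with values $-\alpha,-\beta,-1$ on $A,B,u$. Writing $n$ for the time coordinate and $q$ for the time of $u$, we have

$$\lambda_{\alpha,\beta}=(N-M+O(1))\,\ell-(\sigma+O(1))\,k-n/q.\tag{3}$$

By (L1), these forms are barriers for $F$.

Define $P(s)=0$ on $(0,12]$ and $P(s)=1$ on $(12,20]$, and extend by $P(s+20)=P(s)+2$. Set

$$Q(s,y)=\tfrac12P(s)+2\sigma\,\mathbf 1_{y\notin J}.$$

**Lemma 4.3.** *Let $\lambda$ be $\lambda_{0,1/2}$ or $\lambda_{0,1}$. Every return of class $c$ from $\xi$ to $\xi'$ satisfies*

$$\lambda(c)+Q(\xi')-Q(\xi)\le0,\tag{4}$$

*and the inequality is strict for irregular returns.*

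*Proof.* The left-hand side does not depend on how the return is represented.

By (S2), an $a$-step takes $s\le12$ to $s'\le12$, and $s\le20$ to $s'\le20$. So it does not increase $P$. A $b$-step takes $s\le12$ to $s'\le19$, and $s\le20$ to $s'\le22$. So it increases $P$ by at most $1$. This proves (4) for steps.

Represent an irregular return with class $c=iw+kv$, and put $\Lambda=\lambda(c)+\frac12(P(s')-P(s))$. Observation 1.5(3) and $T\ge N$ give

$$\Lambda\le(i-1)(N-M)-k\sigma+(d(y')-M)+C(1+|i|+|k|).$$

The constant $C$ does not depend on $\sigma,\Delta,M,N$, since the size of the frame is bounded. The term $d(y')-M$ is at most $0$ if the route ends in $S_a$, at most $\sigma$ if it ends in $S_b$, and equal to $-M$ otherwise.

If $i\le0$, then $k$ is bounded below by (L1). Hence $\Lambda<-2\sigma$ for large $N$, which suffices. Otherwise $i=1$ and $k\ge0$ by (L2). If the route ends outside both strips, then $\Lambda\le2C-M<-2\sigma$, which again suffices.

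In the remaining cases $y'\in J$.

* If $y\notin J$, then $\Lambda\le\sigma+2C<2\sigma$.
* If $y\in J$, and either $k\ge2$, or $k=1$ and the route ends in $S_a$, then $\Lambda\le4C-\sigma<0$.
* If $y\in J$, $k=0$ and the route ends in $S_b$, then (N4) gives $\Lambda\le\sigma-\Delta/20+O(1)<0$.

In each case (4) is strict. $\square$

Sum (4) along an orbit segment of $F'$. The pieces at the two ends contribute a quantity that is bounded above, by (3) and because $\lambda(u)<0$. Thus $\lambda_{0,1/2}$ and $\lambda_{0,1}$ are barriers for $F'$. The same proof, with $P(s-10)$ in place of $P(s)$, applies to $\lambda_{1/2,0}$ and $\lambda_{1,0}$.

### 4.4 The two new locks

By (S1), the map $F'_A$ is $(s,y)\mapsto(h(s),y)$ for $s$ near $[-\frac18,\frac18]$ and $|y-\bar y|\le\frac1{10}$. Translate this rectangle by periods so that it lies in the exit of $R$, to the right of $R_0$.

A point of its wall crosses $R_0$ once per period, and the wall is narrower than a fundamental domain of the exit. So the intermediate iterates of the wall are disjoint from it. After shrinking the range of $s$, we obtain a channel $L_a$. We equip it with the height $\bar y$ and the basis

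$$u_a=A,\qquad v_a=2B-u,\qquad w_a=B-u .$$

Its level and row are $\ell_a=2\lambda_{0,1/2}$ and $k_a=-\lambda_{0,1}$. Hence (L1) holds by Section 4.3.

**Verification of (L2).** A route of $L_a$ with both ends in its channel is a sequence of returns. It starts just to the right of the wall at $s=0$ and ends just to the left of the wall at $s=20j$, for some integer $j$. Along it, $P$ goes from $0$ to $2j-1$. Its class is the sum of the classes of the returns, minus $ju$.

Summing (4) for $\lambda_{0,1/2}$ shows that its level is at most $1$. Equality holds exactly when every return is a step, every $a$-step preserves $P$, and every $b$-step increases $P$ by $1$.

Such a sequence is a walk in the graph with vertices $I_0=(0,12]$ and $I_1=(12,20]$ modulo $20$, a loop labeled $a$ at each vertex, and an edge labeled $b$ in each direction. In the language of [2], this is the subgraph belonging to the face of the cycle polytope on which (4) is an equality.

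A walk from $I_0$ to $I_1$ decomposes into loops, $j-1\ge0$ copies of the cycle of length two, and one remaining edge. These contribute $u_a$, $v_a$ and $w_a$ respectively. The row is therefore $j-1\ge0$, which proves (L2).

**Verification of (L3).** The backward $h$-orbit of $3$ converges to $\frac18$. By (S1), there is thus a route of class $w_a$ that starts at height $\bar y$, reaches $(3,\bar y)$ by $a$-steps, and continues

$$3\xrightarrow{\,a\,}\tfrac{23}2\xrightarrow{\,b\,}18\xrightarrow{\,a\,}\tfrac{39}2\xrightarrow{\,a\,}\cdots.\tag{5}$$

From $s=\frac{39}2$ on, its height is a constant $Y$, and $\partial y'/\partial y>0$ at this route.

We show that $Y$ is maximal. Any route of class $w_a$ from height $\bar y$ has exactly one $b$-step.

* The earlier steps start and end in $(0,12]$. By (S2) and (S3), they keep the height at most $\bar y$.
* The $b$-step ends beyond $12$, so it starts in $(11,12]$ and ends at $s'\le19$.
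* The later steps start and end in $(12,20]$, so they start in $(17,20]$. The first of them starts in $(17,19]$.

The $b$-step and the next step therefore act on heights by the same increasing affine maps as in (5). After them the height lies in $(\bar y,Y]$, and the remaining steps cannot increase it.

It remains to find a higher route of class $w_a+v_a$. Define $x_1,x_3\in(1,\frac32)$ and $x_2,x_4\in(2,3)$ by

$$h(x_1)=3,\qquad h(x_2)=10+x_1,\qquad h(x_3)=x_2,\qquad h(x_4)=10+x_3 .$$

By (S1), some orbit from the exit of $L_a$ reaches $(x_4,\bar y)$ by $a$-steps and continues

$$x_4\xrightarrow{\,a\,}10+x_3\xrightarrow{\,b\,}10+x_2\xrightarrow{\,b\,}20+x_1\xrightarrow{\,a\,}23 .$$

It then follows (5), shifted by one period. Its height at $20+x_1$ is positive, so its height at $23$ is strictly greater than $\bar y$. Its final height is thus strictly greater than $Y$. Both this height and $Y$ are within $\frac1{50}$ of $\bar y$, so they belong to the channel. The route has three $b$-steps and $j=2$, so its level and row are both $1$. This proves (L3).

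Hence $L_a$ is a lock. Conjugating the argument by $\iota$ gives a lock $L_b$ with basis $(B,\,2A-u,\,A-u)$. The two are independent, since $\lambda_{0,1/2}$ and $\lambda_{0,1}$ are negative on $B$, while $\lambda_{1/2,0}$ and $\lambda_{1,0}$ are negative on $A$.

### 4.5 The other locks

*Proof of Theorem 4.1.* It remains to check that each $L_i$ is still a lock and is independent of $L_a$ and $L_b$.

Every point of a channel converges, in forward or backward time, to a periodic orbit of its wall. The locks $L$ and $L_i$ have distinct rotation vectors. So the orbit of the wall of $L$ avoids the channel of $L_i$, and no route of $L_i$ for $F$ meets $R_0$. For small $\varepsilon$, the channel of $L_i$ and all its routes therefore persist for $F'$. Any new route contains a complete stay in $R_0$, from entrance to exit.

Let $\lambda$ be one of the two barriers of $L_i$. It is bounded above on $F$-orbit segments, and $\lambda(u)<0$. A complete stay lasts at least $N-O(1)$ iterations of $F'_u$, where the error does not depend on $N$. Hence an $F'$-orbit segment with $r$ complete stays satisfies

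$$\lambda\le C'(r+1)-rN|\lambda(u)|,$$

with $C'$ independent of $N$. For large $N$, it follows that $\lambda$ is a barrier for $F'$ and that every new route of $L_i$ has negative level. So (L1), (L2) and (L3) persist.

Finally, let $N\to\infty$ with the other parameters fixed. Then $A/N$ and $B/N$ tend to $u$, and $\lambda_{\alpha,\beta}/N$ tends to $\ell$ by (3). The strict inequalities expressing the independence of $L$ and $L_i$ thus give the independence of $L_a$ and $L_b$ from $L_i$. They also show that $[A]$ and $[B]$ tend to $[u]$. By Proposition 4.2, $F'$ can be taken arbitrarily close to $F$. $\square$
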